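\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\title{The Generalized Tuza Conjecture Holds Asymptotically}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For an $r$-uniform hypergraph $H$, let $\nu(H)$ be the maximum number of edges no two of which share $r-1$ vertices, and $\tau(H)$ the minimum number of $(r-1)$-sets such that every edge contains one of them. Generalizing Tuza's conjecture, Aharoni and Zerbib conjectured that $\tau(H)\le\lceil\frac{r+1}2\rceil\nu(H)$. Wang recently proved $\tau^*(H)\le\frac{r+1}2\nu(H)$ for the fractional relaxation $\tau^*$. We prove that the integral cover number itself satisfies $\tau(H)\le(\frac12+o(1))\,r\,\nu(H)$ as $r\to\infty$, uniformly in $H$. The constant $\frac12$ is best possible. We also show that $\tau/\tau^*$ can be arbitrarily close to $r/2$, answering a question of Guruswami and Sandeep.
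\end{abstract}

\section{Introduction}

An \emph{$r$-graph} $H$ is a finite set of $r$-element sets, called edges. The \emph{facets} of an edge $e$ are its $(r-1)$-subsets. We write $\partial e$ for the set of facets of $e$, and $\partial H=\bigcup_{e\in H}\partial e$. Two distinct edges are \emph{adjacent}, or \emph{neighbors}, if they share a facet. In this paper a \emph{matching} is a set of pairwise nonadjacent edges, and a \emph{cover} is a set of facets that meets every $\partial e$. Let $\nu(H)$ be the maximum size of a matching and $\tau(H)$ the minimum size of a cover. Let $\tau^*(H)$ be the fractional relaxation of $\tau(H)$. By duality it is the maximum weight of a \emph{fractional matching}, a nonnegative weighting of the edges in which the edges containing any facet have total weight at most $1$.

Trivially $\nu\le\tau^*\le\tau\le r\nu$. Aharoni and Zerbib~\cite{AZ} conjectured that
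\begin{equation}\label{eq:AZ}
\tau(H)\le\Big\lceil\frac{r+1}2\Big\rceil\nu(H),
\end{equation}
which is an equality for the complete $r$-graph on $r+1$ vertices. The case $r=3$ contains Tuza's conjecture on triangles~\cite{Tuza}.

\paragraph{Previous results.}
For $r=3$, Haxell's bound $\tau\le\frac{66}{23}\nu$ for triangles~\cite{Haxell} extends to all $3$-graphs~\cite{AZ}, and for triangles it was recently improved in \cite{T1,T2,T3}. For general $r$, \eqref{eq:AZ} is known when every facet lies in at most two edges~\cite{AZ} and when $\nu\le3$ (Parker~\cite{Parker}). Basit and Galvin~\cite{BG} proved $\tau\le(\frac12+o(1))r\nu$ for \emph{random} $r$-graphs.

For arbitrary $r$-graphs, progress has been on the two fractional relaxations of \eqref{eq:AZ}, which Krivelevich~\cite{Kri} proved for triangles. Wang~\cite{Wang}, improving on \cite{AZ,BMSSZ}, and Guruswami and Sandeep~\cite{GS} proved, respectively,
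\[
\tau^*(H)\le\frac{r+1}2\,\nu(H)\qquad\text{and}\qquad
\tau(H)\le\Big(\frac r2+O(\sqrt{r\log r})\Big)\tau^*(H).
\]
To our knowledge, no bound $\tau\le cr\nu$ with an absolute constant $c<1$ was known for large $r$.

\paragraph{New results.}
Our main theorem replaces $\tau^*$ by $\tau$ in Wang's theorem, at the cost of a lower-order term.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every $r$-graph $H$ with $r\ge2$ satisfies
\[
\tau(H)\le\Big(\frac12+\frac{C}{(\log r)^{1/6}}\Big)\,r\,\nu(H).
\]
\end{theorem}

Thus $\sup_H\tau(H)/\nu(H)=(\frac12+o(1))r$, as \eqref{eq:AZ} predicts. We do not prove the exact inequality \eqref{eq:AZ}, and Theorem~\ref{thm:main} gives nothing new for small $r$.

The method also refines the fractional bound. It shows that $\tau^*/\nu$ can be near $r/2$ only if some $r+1$ vertices span an almost complete $r$-graph.

\begin{theorem}\label{thm:frac}
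There is an absolute constant $C$ with the following property. If every $(r+1)$-set contains at most $\omega$ edges of an $r$-graph $H$, where $r\ge2$ and $\omega\ge 2r/\sqrt{\log r}$, then
\[
\tau^*(H)\le\Big(\frac12+\frac{C}{(\log r)^{1/6}}\Big)\,\omega\,\nu(H).
\]
\end{theorem}

The constant $\frac12$ is again optimal, since $\omega\ge2$ edges inside one $(r+1)$-set have $\nu=1$ and $\tau^*=\omega/2$.

Guruswami and Sandeep~\cite{GS} asked whether $\tau/\tau^*$ can grow with $r$. We show that their upper bound is asymptotically sharp. So Theorem~\ref{thm:main} cannot be obtained by multiplying Wang's bound by a bound on $\tau/\tau^*$.

\begin{theorem}\label{thm:gap}
For every $r\ge3$ and $\delta>0$ there is an $r$-partite $r$-graph $H$ with $\tau(H)>(\frac r2-\delta)\,\tau^*(H)$.
\end{theorem}

In an $r$-partite $r$-graph every $(r+1)$-set contains at most two edges, so Theorem~\ref{thm:frac} has no analogue for $\tau$.

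\paragraph{Method.}
Section~\ref{sec:pack} rounds suitable edge weights to a matching. Section~\ref{sec:cover} rounds facet weights to a random partial cover. In Section~\ref{sec:main} we minimize an upper estimate for the cost of this cover, and the first-order conditions at the minimum give exactly the edge weights that Section~\ref{sec:pack} needs.

The matching comes from a variant of Martinsson's random process, analyzed with his change of measure~\cite{Mar}. Capped weights are used in \cite{BFSSZ}, and a sharp bound for graphs of girth five is proved in \cite{ADN}. Here we must deal with two crossing families of large cliques. The cover combines threshold rounding in the style of Lov\'asz (see~\cite{AHK}) with sums of random vertex labels, as in \cite{GS}. The idea of letting a small part of an edge repair failures of the rest is adapted from Pikhurko's Tur\'an systems~\cite{Pik}.

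\paragraph{Conventions.}
Logarithms are natural. For weights $p$ and a set $S$ we write $p(S)=\sum_{i\in S}p_i$. Since $\tau\le r\nu$, it suffices to prove Theorems~\ref{thm:main} and~\ref{thm:frac} for $r$ above an absolute constant, and we assume this in Sections~\ref{sec:pack}--\ref{sec:main}. There all implied constants are absolute, and
\[
\eps=(\log r)^{-1/6},\qquad K=\exp(3\eps^{-3}).
\]
Thus $\eps$ is small and $\exp(O(\eps^{-5}))=r^{o(1)}$. In particular $1/\eps$ and $K$ are $r^{o(1)}$.

\section{From edge weights to a matching}\label{sec:pack}

A \emph{block} is the set of edges of $H$ inside an $(r+1)$-set. A block has at most $r+1$ edges, and they are pairwise adjacent. Two adjacent edges lie in exactly one block.

\begin{proposition}\label{prop:pack}
Let the edges of $H$ be linearly ordered and have weights $p_e\ge0$. For $f\in H$ and $s\in\partial f$ let $\lambda_{f,s}=\sum_{e<f,\ e\supset s}p_e$. Suppose that
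\begin{itemize}
\item[(P1)] $p(B)\le1$ for every block $B$;
\item[(P2)] all $\lambda_{f,s}$ are less than $1$, and $p_f\le\frac Kr\prod_{s\in\partial f}(1-\lambda_{f,s})$ for every $f\in H$.
\end{itemize}
Then $\nu(H)\ge(1-O(\eps))\,p(H)$.
\end{proposition}

\begin{proof}
Let $N_f$ be the set of neighbors of $f$ that precede $f$. Then $p(N_f)=\sum_s\lambda_{f,s}\le r$.

\medskip\noindent\emph{Step 1: cleaning.}
Call an edge $f$ \emph{big} if $p_f\ge\eps^{10}/r$, and a block $B$ \emph{heavy} if $p(B)\ge\eps^3$. By (P2), a big edge satisfies
\[
p(N_f)\le\log(K\eps^{-10})\le h:=4\eps^{-3}.
\]
The non-big edges of a block have total weight at most $2\eps^{10}$. So the big edges of a heavy block have total weight $b\ge\eps^3/2$, and the sum of $p_ep_f$ over pairs $e<f$ of them is at least $b(b-K/r)/2\ge\eps^6/16$. Over all heavy blocks, these sums add up to at most $\sum_{f\text{ big}}p_f\,p(N_f)\le h\,p(H)$. Hence there are at most $64\eps^{-9}p(H)$ heavy blocks.

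Delete every non-big edge that lies in a heavy block. This removes weight at most $128\eps\,p(H)$ and preserves (P1) and (P2). We may therefore assume that each edge $f$ satisfies at least one of the following:
\begin{itemize}
\item[(I)] every block containing $f$ has weight less than $\eps^3$;
\item[(II)] $p(N_f)\le h$.
\end{itemize}

\noindent\emph{Step 2: the process.}
Let $\theta=r^{-1/2}$. Give each edge a variable $w_e$ with initial value $w_e^0=(1-6\eps)p_e\le\theta$. Process the edges in order. At step $g$, let $q_g$ be the current value of $w_g$, and select $g$ with probability $q_g$. Then, for each later neighbor $e$ of $g$:
\begin{itemize}
\item if $g$ was selected, set $w_e=0$;
\item otherwise divide $w_e$ by $1-q_g$, and if the result exceeds $\theta$, set $w_e=0$.
\end{itemize}
We always have $q_g\le\theta$, and the selected edges form a matching $M$.

Fix $f$ and put $R=\prod_{e\in N_f}(1-q_e)$. Let $Q$ be the law of the steps before $f$ in the modified process in which edges of $N_f$ are never selected, the update rules being unchanged. In the original process, a history that selects no edge of $N_f$ has $R$ times its $Q$-probability. After such a history, $q_f=w_f^0/R$ if $w_f^0/R\le\theta$, and $q_f=0$ otherwise. After any other history $q_f=0$. Therefore
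\[
\Pr(f\in M)=\E_Q[Rq_f]=w_f^0\,Q(R\ge w_f^0/\theta).
\]
We will show that
\begin{equation}\label{eq:goal}
Q\big(R\ge p_f\sqrt r\big)\ge1-\eps.
\end{equation}
This gives $\E|M|\ge(1-7\eps)p(H)$, as required. From now on we work under $Q$.

\medskip\noindent\emph{Step 3: rows and columns.}
Each edge of $N_f$ is $f-a+b$ for unique vertices $a\in f$ and $b\notin f$. The edges of $N_f$ with a given $a$ form a \emph{row}, and those with a given $b$ form a \emph{column}. Rows and columns are called \emph{lines}. A row and a column share at most one edge, and two edges of $N_f$ are adjacent exactly when they lie in a common line. The row $\Lambda_s$ of edges containing $s\in\partial f$ has weight $\lambda_s:=\lambda_{f,s}$. Each column lies in a block containing $f$. So every line has weight at most $1$.

An edge $g\ne f$ that is not adjacent to $f$ has at most four neighbors in $N_f$. Indeed, if it is adjacent to $f-a+b$, then $|f\cap g|=r-2$, $a\in f\setminus g$ and $b\in g\setminus f$.

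For $e\in N_f$ define a martingale $X_e$ with initial value $w_e^0$ as follows. Suppose that $g<e$ is a neighbor of $e$ outside $N_f$, and that $w_e>0$ at the start of step $g$. At this step multiply $X_e$ by $0$ if $g$ is selected, and by $1/(1-q_g)$ if not. At all other steps leave $X_e$ unchanged. As long as $w_e>0$, we have $w_e=X_e/\prod_g(1-q_g)$, where $g$ runs over the processed neighbors $g<e$ of $e$ in $N_f$. Hence $X_e\le w_e\le\theta$ before any change of $X_e$, and $X_e\le2\theta$ at all times.

For a line $\Lambda$, let $R_\Lambda$ be the running product of $1-q_e$ over its processed edges, and let $R_\Lambda(e)$ be its value just before step $e$. If $\Lambda$ and $\Lambda'$ are the two lines through $e$, the formula for $w_e$ gives
\begin{equation}\label{eq:q}
q_e\,R_\Lambda(e)\,R_{\Lambda'}(e)\le X_e.
\end{equation}
Here $X_e$ can be taken at its final value, since it does not change from step $e$ on. By telescoping, at all times
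\begin{equation}\label{eq:tele}
1-R_\Lambda=\sum_{e\in\Lambda\text{ processed}}q_eR_\Lambda(e).
\end{equation}

\noindent\emph{Step 4: concentration.}
For fixed coefficients $a_e\in[0,1]$, consider the process
\[
Z=\prod_{e\in N_f}\Big(1+\frac{\eps a_eX_e}{2\theta}\Big)^{1/4}.
\]
At most four of the $X_e$ can change in a given step. So $Z$ is multiplied by the geometric mean of four nonnegative variables, each of conditional mean $1$. By the AM--GM inequality, $Z$ is a supermartingale. We have $y/(1+\eps)\le\log(1+y)\le y$ for $0\le y\le\eps$. Hence Markov's inequality shows that, with probability at least $1-\exp(-\eps^4/(8\theta))\ge1-r^{-3}$, the final values satisfy
\begin{equation}\label{eq:conc}
\sum_ea_eX_e\le(1+\eps)\Big(\sum_ea_ew_e^0+\eps^3\Big)\le(1-5\eps)\sum_ea_ep_e+2\eps^3.
\end{equation}

Let $\kappa(y)=-\log(1-y)/y$ on $[0,1)$, with $\kappa(0)=1$. This function is increasing and $\kappa(y)\le1/(1-y)$. For $s\in\partial f$ put $m_s=\max\{\eps,(1-\eps)\lambda_s\}$ and $c_s=\kappa(m_s)$. Then
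\begin{equation}\label{eq:c}
c_s\le1/\eps\qquad\text{and}\qquad c_s\le\kappa(\lambda_s)/(1-\eps).
\end{equation}
Group the columns of weight less than $\eps^3$ greedily into at most $r\eps^{-3}+1$ bundles, each of weight at most $2\eps^3$. There are at most $r\eps^{-3}$ other columns. Apply \eqref{eq:conc} to the indicator of each bundle, of each other column, of each row, and of $N_f$. Apply it also to the coefficients $a_e=\eps c_s$ for $e\in\Lambda_s$. These are at most $r^2$ inequalities, so they all hold with probability at least $1-1/r\ge1-\eps$.

Assume that they hold. Then $X(\Lambda)\le1-4\eps$ for every line, and $X(\Lambda)\le4\eps^3$ for every column of weight less than $\eps^3$. It remains to deduce that $R\ge p_f\sqrt r$.

\medskip\noindent\emph{Step 5: case (I).}
We claim that at all times $R_\Lambda\ge\eps$ for every row and $R_\Lambda\ge1-\eps$ for every column. Suppose this holds up to the start of a step. After the step, \eqref{eq:q} and \eqref{eq:tele} give
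\[
1-R_\Lambda\le\frac{X(\Lambda)}{1-\eps}\le1-\eps\quad\text{for rows},\qquad
1-R_\Lambda\le\frac{X(\Lambda)}{\eps}\le4\eps^2\le\eps\quad\text{for columns}.
\]
This proves the claim. It also shows that at the end $R_{\Lambda_s}\ge1-Y_s$, where $Y_s=X(\Lambda_s)/(1-\eps)$. By \eqref{eq:conc},
\[
Y_s\le(1-4\eps)\lambda_s+3\eps^3\le m_s;
\]
for the last inequality, consider $\lambda_s\ge\eps^2$ and $\lambda_s<\eps^2$ separately. Thus $-\log(1-Y_s)\le c_sY_s$. By \eqref{eq:conc} and \eqref{eq:c},
\[
-\log R\le\sum_sc_sY_s\le1+\frac{1-5\eps}{(1-\eps)^2}\sum_s\kappa(\lambda_s)\lambda_s\le1-\sum_s\log(1-\lambda_s).
\]
Now (P2) gives $R\ge rp_f/(3K)\ge p_f\sqrt r$.

\medskip\noindent\emph{Step 6: case (II).}
By \eqref{eq:conc}, $X(N_f)\le h$. Call a line \emph{thick} if $X(\Lambda)>\eps/4$, and \emph{thin} otherwise. There are at most $8h/\eps$ thick lines. We claim that at all times $R_\Lambda\ge\eps$ for every line and $R_\Lambda\ge1-\eps$ for every thin line.

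Suppose this holds up to the start of a step, and consider \eqref{eq:tele} after the step. At most $8h/\eps$ terms come from edges whose other line is thick, and each of them is at most $\theta$. By \eqref{eq:q}, each remaining term is at most $X_e/(1-\eps)$. Therefore
\[
1-R_\Lambda\le\frac{X(\Lambda)}{1-\eps}+\frac{8h\theta}{\eps}\le\frac{X(\Lambda)}{1-\eps}+\frac\eps2 .
\]
This is at most $1-\eps$ for all lines and at most $\eps$ for thin lines, which proves the claim. So $q_e\le X_e/\eps^2$ by \eqref{eq:q}, and
\[
R\ge\exp\Big(-2\sum_{e\in N_f}q_e\Big)\ge\exp(-8\eps^{-5})\ge K/\sqrt r\ge p_f\sqrt r.
\]
This completes the proof of \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frac}]
Let $y$ be a maximum fractional matching. The edges with $y_e>\frac12$ form a matching, so their total weight is at most $\nu(H)$. Put $p_e=0$ on these edges and $p_e=2y_e/\omega\le1/\omega$ on the others. Then (P1) holds. In any order, all $\lambda_{f,s}$ and $p_f$ are at most $2/\omega\le\eps^{-3}/r$. Hence $\prod_s(1-\lambda_{f,s})\ge\exp(-2\eps^{-3})$, and (P2) holds. Proposition~\ref{prop:pack} gives $\tau^*(H)\le\nu(H)+\frac\omega2p(H)\le(\frac12+O(\eps))\,\omega\,\nu(H)$.
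\end{proof}

\section{From facet weights to a partial cover}\label{sec:cover}

For $a\ge0$ define
\[
G(a)=\inf_{0<\rho<1}\Big(-\log(1-\rho)+\frac a\rho\Big).
\]
The function $G$ is concave and nondecreasing with $G(0)=0$, so it is subadditive. For $a>0$ the infimum is attained at the solution $\rho(a)\in(0,1)$ of $\rho^2/(1-\rho)=a$. The function $\rho(a)$ is smooth and increasing, it tends to $0$ as $a\to0$, and
\begin{equation}\label{eq:Gder}
G'(a)=1/\rho(a),\qquad G(a)-aG'(a)=-\log(1-\rho(a)).
\end{equation}
With $b=\rho/(1-\rho)$, the expression in the infimum is at most $b+a+a/b$. So $G(a)\le a+2\sqrt a$. In particular $G$ is continuous at $0$, and by AM--GM
\begin{equation}\label{eq:Gup}
G(ty)\le\eps t/r+(t+r/\eps)\,y\qquad(t,y\ge0).
\end{equation}
Finally, writing $y_+=\max\{y,0\}$, we have
\begin{equation}\label{eq:Gkey}
(1-b)_+\le\exp\big(a-G(ab)\big)\qquad(a,b\ge0).
\end{equation}
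For $0<b<1$ this follows by taking $\rho=b$ in the definition of $G(ab)$, and otherwise it is trivial.

Given weights $\sigma_s\ge0$ on $\partial H$, put
\[
\Gamma_e(t)=\sum_{s\in\partial e}G(t\sigma_s).
\]

\begin{proposition}\label{prop:cover}
For all weights $\sigma_s\ge0$ there is a random set $\cC\subseteq\partial H$ with $\E|\cC|\le(1+O(\eps))\frac r2\sigma(\partial H)$ such that, for every edge $e$, the probability $\pi_e=\Pr(\cC\cap\partial e=\emptyset)$ satisfies
\begin{itemize}
\item[(a)] $\pi_e\le\exp\big(-\frac r2\sigma(\partial e)\big)$;
\item[(b)] $\pi_e\le\exp\big(\eps^{-3}+(1-2\eps)t-\Gamma_e(t)\big)$ for every $t>0$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: labels.}
Identify $\mathbb R/\mathbb Z$ with $[0,1)$, and write $\langle y\rangle$ for the fractional part of $y$. Independently, each vertex $v$ is \emph{silent} with probability $\eps$ and \emph{active} otherwise. A silent vertex has label $z_v=0$, and an active vertex has an independent uniform label $z_v\in\mathbb R/\mathbb Z$. Let $z_*$ be one more independent uniform element. For a vertex set $S$ put $u(S)=\langle z_*+\sum_{v\in S}z_v\rangle$. Each $u(S)$ is uniform and independent of the states and labels of the vertices.

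For $\zeta\in\mathbb R/\mathbb Z$ and $x\in[0,1]$, let $n_{S,\zeta}(x)$ be the number of active $v\in S$ with $\langle\zeta-z_v\rangle\le x$. Define the \emph{deficits}
\[
D(S,\zeta)=\sup_{0\le x\le1}\big((1-2\eps)rx-n_{S,\zeta}(x)\big)_+,\qquad D^*(S)=\sup_\zeta D(S,\zeta).
\]
Removing a vertex from $S$ cannot decrease either deficit.

Fix a facet $s$ and a point $\zeta$. For $0\le j\le r$, the variable $n_{s,\zeta}(j/r)$ is binomial with parameters $r-1$ and $(1-\eps)j/r$, so
\[
\E\exp\big(-\eps\, n_{s,\zeta}(j/r)\big)\le\exp\big(-(1-\tfrac1r)(1-\eps)(\eps-\tfrac{\eps^2}2)j\big)\le\exp\big(-\eps(1-\tfrac74\eps)j\big).
\]
If $D(s,\zeta)>L\ge0$, then $n_{s,\zeta}(j/r)\le(1-2\eps)j+1-L$ for some integer $j\in[0,r]$. Markov's inequality gives
\[
\Pr\big(D(s,\zeta)>L\big)\le\sum_{j\ge0}\exp\big(\eps(1-L)-\eps^2j/4\big)\le5\eps^{-2}\exp(-\eps L).
\]
If $\zeta'$ is $\zeta$ rounded down to a multiple of $1/r$, then $n_{s,\zeta}(x)\ge n_{s,\zeta'}(x-1/r)$ for $x\ge1/r$, so $D(s,\zeta)\le D(s,\zeta')+1$. Put $L_0=\eps^{-3/2}$. Conditioning on $u(s)$ gives the first of the following bounds, and a union bound over the $r$ values of $\zeta'$ gives the second:
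\begin{equation}\label{eq:tails}
\Pr\big(D(s,u(s))>L_0\big)\le\eps^4,\qquad \Pr\big(D^*(s)>\sqrt r\big)\le r^{-2}.
\end{equation}

\noindent\emph{Step 2: the set $\cC$.}
Let $x_s=(1+8\eps)r\sigma_s/2$. Independently of everything else, \emph{mark} each facet $s$ with probability $\min\{1,\eps^{-3}x_s\}$. Put $s$ in $\cC$ if at least one of the following holds:
\begin{itemize}
\item[(C1)] $u(s)\le x_s$;
\item[(C2)] $s$ is marked and $D(s,u(s))>L_0$;
\item[(C3)] $x_s\ge1/r$ and $D^*(s)>\sqrt r$.
\end{itemize}
By \eqref{eq:tails}, $\Pr(s\in\cC)\le(1+\eps+1/r)x_s$. This gives the bound on $\E|\cC|$.

Fix $e=\{v_1,\dots,v_r\}$. Write $s_i=e-v_i$, $x_i=x_{s_i}$ and $\sigma_i=\sigma_{s_i}$, numbered so that $x_1\le\dots\le x_r$. If $x_r\ge1$ then $\pi_e=0$, so assume $x_r<1$. Let $\zeta=u(e)$ and $D=D(e,\zeta)$. If $v_i$ is active, put $U_i=\langle\zeta-z_{v_i}\rangle=u(s_i)$. If $v_i$ is silent, put $U_i=\infty$. The $U_i$ are independent and identically distributed, with $\Pr(U_i\le x)=(1-\eps)x$ on $[0,1]$. By (C1), if $e$ is uncovered then the event
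\[
\cE=\{U_i>x_i\text{ for all }i\}
\]
occurs. Since $\Pr(\cE)\le\exp(-(1-\eps)\sum_ix_i)$, we obtain (a).

\medskip\noindent\emph{Step 3: small deficit.}
Condition on the multiset $\{U_1,\dots,U_r\}$. It determines $D$ and the function $n(x)=n_{e,\zeta}(x)=|\{i:U_i\le x\}|$, and its elements are assigned to the indices by a uniform random permutation. Reveal $U_r,U_{r-1},\dots,U_1$ in turn. If $U_j>x_j$ for all $j>i$, then all $n(x_i)$ elements that are at most $x_i$ are among the $i$ remaining ones. So the conditional probability of $\cE$ is
\[
\prod_{i=1}^r\Big(1-\frac{n(x_i)}i\Big)_+\le\exp\Big(\mu\frac{r(r+1)}2-\sum_iG\big(\mu n(x_i)\big)\Big)
\]
for any $\mu>0$, by \eqref{eq:Gkey} with $a=i\mu$.

Take $\mu=2(1-5\eps)t/r^2$, and suppose that $D\le L\le\sqrt r$. Then
\[
\mu n(x_i)+\mu L\ge\mu(1-2\eps)rx_i=(1-5\eps)(1-2\eps)(1+8\eps)\,t\sigma_i\ge t\sigma_i.
\]
By subadditivity, $\sum_iG(\mu n(x_i))\ge\Gamma_e(t)-rG(\mu L)$. Also
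\[
rG(\mu L)\le 2tL/r+2\sqrt{2tL}\le 2t/\sqrt r+\eps t+2L/\eps.
\]
Since $\mu r(r+1)/2=(1-5\eps)(1+1/r)t$, we conclude that
\begin{equation}\label{eq:perm}
\Pr(\cE\text{ and }D\le L)\le\exp\big(2L/\eps+(1-3\eps)t-\Gamma_e(t)\big)\qquad(0\le L\le\sqrt r).
\end{equation}

\noindent\emph{Step 4: proof of (b).}
If $x_r<1/r$, then $\sigma(\partial e)\le2/r$, and \eqref{eq:Gup} gives $\Gamma_e(t)\le2\eps t+2/\eps$. In this case the bound in (b) exceeds $1$. So assume $x_r\ge1/r$.

Suppose first that $t\ge r^{2/3}$. If $D>\sqrt r$, then $D^*(s_r)>\sqrt r$ and $e$ is covered by (C3). So (b) follows from \eqref{eq:perm} with $L=\sqrt r$, because $2\sqrt r/\eps\le\eps t$.

Now suppose that $t<r^{2/3}$. As $\sigma_i\le2x_i/r<2/r$, we have $G(t\sigma_i)\le G(2r^{-1/3})\le\eps$. By \eqref{eq:Gup} we also have $G(t\sigma_i)\le\eps t/r+\eps^{-2}x_i$. Hence
\[
\Gamma_e(t)\le\eps t+\sum_i\min\{\eps,\eps^{-2}x_i\}.
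\]
If $v_i$ is silent, then $u(s_i)=\zeta$, so $D(s_i,u(s_i))\ge D$. Thus, if $D>L_0$ and $e$ is uncovered, then by (C2) there is no $i$ for which $v_i$ is silent and $s_i$ is marked. The probability that there is no such $i$ is
\[
\prod_i\big(1-\min\{\eps,\eps^{-2}x_i\}\big)\le\exp\big(\eps t-\Gamma_e(t)\big).
\]
Adding \eqref{eq:perm} with $L=L_0$ gives (b), since $1+\exp(2\eps^{-5/2})\le\exp(\eps^{-3})$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Assume $H\ne\emptyset$. Put $A=2\eps^{-3}$ and $T=(A+1)|H|$, and define
\[
\phi(y)=\min\{1,\exp(A-y)\},\qquad
\Phi(y)=\int_y^\infty\phi=\begin{cases}A+1-y&\text{if }y\le A,\\ \exp(A-y)&\text{if }y\ge A.\end{cases}
\]
Then $\Phi'=-\phi$, and
\begin{equation}\label{eq:Phi}
\Phi(y)\ge\max\{A-y,\phi(y)\},\qquad \Phi(y)+y\phi(y)=\phi(y)\big(A+1-\log\phi(y)\big)\le A+1.
\end{equation}
For $\sigma\in[0,\infty)^{\partial H}$ and $(t_e)\in(0,T]^H$, let $\ell_e=\Gamma_e(t_e)-t_e$ and
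\[
\Psi=\sigma(\partial H)+\frac1{r+1}\sum_{e\in H}\frac{\Phi(\ell_e)}{t_e}.
\]
On a sublevel set of this continuous function, $\sigma$ is bounded. So each $\ell_e$ is bounded above, and hence each $t_e$ is bounded away from $0$. Sublevel sets are therefore compact, and $\Psi$ attains its minimum. Fix a minimizer. We will show that
\begin{align}
\tau(H)&\le(1+O(\eps))\,\frac{r+1}2\,\Psi+\frac{\nu(H)}2,\label{eq:upper}\\
\Psi&\le(1+O(\eps))\,\nu(H)+\frac1{r+1}.\label{eq:lower}
\end{align}
As $\nu(H)\ge1$, these two inequalities prove the theorem.

\paragraph{Proof of \eqref{eq:upper}.}
Apply Proposition~\ref{prop:cover} to $\sigma$. We claim that every edge $e$ satisfies
\begin{equation}\label{eq:pi}
(1-2\eps)\,\pi_e\le\Phi(\ell_e)/t_e.
\end{equation}
Write $\ell=\ell_e$ and $t=t_e$. There are three cases.
\begin{itemize}
\item Suppose $\pi_e>\eps$. By (a), $r\sigma(\partial e)\le2\log(1/\eps)$. Then \eqref{eq:Gup} gives $\Gamma_e(t)\le2\eps t+A$, so $\Phi(\ell)/t\ge(A-\ell)/t\ge1-2\eps$.
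\item Suppose $\pi_e\le\eps$ and $A-\ell\ge\eps t$. Then $\Phi(\ell)/t\ge\eps\ge\pi_e$.
\item Suppose $A-\ell<\eps t$. Then $\exp(A-\ell-\eps t)\le\phi(\ell)\le\Phi(\ell)$, and (b) gives
\[
\pi_e\le\exp(A/2-\ell-2\eps t)\le\exp(-A/2-\eps t)\,\Phi(\ell)\le\frac{\exp(-A/2)}{\eps t}\,\Phi(\ell)\le\frac{\Phi(\ell)}t.
\]
\end{itemize}
This proves \eqref{eq:pi}.

Let $H'$ be the set of edges not covered by $\cC$. As in \cite{AZ}, take a maximal family of disjoint pairs of adjacent edges of $H'$. Each pair is covered by one facet, and the unpaired edges form a matching. So $\tau(H')\le(|H'|+\nu(H))/2$. Taking expectations,
\[
\tau(H)\le\E|\cC|+\frac12\sum_e\pi_e+\frac{\nu(H)}2.
\]
Now \eqref{eq:upper} follows from \eqref{eq:pi} and the bound on $\E|\cC|$.

\paragraph{Proof of \eqref{eq:lower}.}
Since $G'(a)\to\infty$ as $a\to0$ and $\Phi'<0$, the minimizer has $\sigma_s>0$ for every $s\in\partial H$. Put
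\[
p_e=\frac{\phi(\ell_e)}{r+1},\qquad \rho_{e,s}=\rho(t_e\sigma_s),\qquad \eta_e=-\sum_{s\in\partial e}\log(1-\rho_{e,s})\ge0.
\]
By \eqref{eq:Gder}, the equation $\partial\Psi/\partial\sigma_s=0$ reads
\begin{equation}\label{eq:stat}
\sum_{e\supset s}\frac{p_e}{\rho_{e,s}}=1.
\end{equation}
Next, $\partial\Psi/\partial t_e=-\Delta_e/((r+1)t_e^2)$, where
\[
\Delta_e=\Phi(\ell_e)+\phi(\ell_e)\,t_e\big(\Gamma_e'(t_e)-1\big).
\]
By minimality $\Delta_e\ge0$, with equality unless $t_e=T$. By \eqref{eq:Gder} we have $t_e(\Gamma_e'(t_e)-1)=\ell_e-\eta_e$, so \eqref{eq:Phi} gives
\begin{equation}\label{eq:Delta}
0\le\Delta_e=\phi(\ell_e)\big(A+1-\log\phi(\ell_e)-\eta_e\big)\le A+1.
\end{equation}
Multiplying \eqref{eq:stat} by $\sigma_s$ and summing over $s$ gives $\sigma(\partial H)=\sum_ep_e\Gamma_e'(t_e)$. Hence, by the choice of $T$,
\begin{equation}\label{eq:value}
\Psi=p(H)+\frac1{r+1}\sum_e\frac{\Delta_e}{t_e}\le p(H)+\frac1{r+1}.
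\end{equation}

Order the edges so that $t_e$ is nondecreasing. We check the hypotheses of Proposition~\ref{prop:pack}. Condition (P1) holds because $p_e\le1/(r+1)$. If $e<f$ share the facet $s$, then $\rho_{e,s}\le\rho_{f,s}$. So by \eqref{eq:stat},
\[
\lambda_{f,s}\le\rho_{f,s}\sum_{e<f,\ e\supset s}\frac{p_e}{\rho_{e,s}}\le\rho_{f,s}<1.
\]
By \eqref{eq:Delta}, $\phi(\ell_f)\le\exp(A+1-\eta_f)$. Therefore
\[
p_f\le\frac{\exp(A+1)}{r+1}\prod_{s\in\partial f}(1-\rho_{f,s})\le\frac Kr\prod_{s\in\partial f}(1-\lambda_{f,s}),
\]
which is (P2). Proposition~\ref{prop:pack} gives $p(H)\le(1+O(\eps))\nu(H)$. With \eqref{eq:value}, this proves \eqref{eq:lower} and Theorem~\ref{thm:main}. \qed

\section{Proof of Theorem~\ref{thm:gap}}

We use the following consequence of the hypergraph container theorem~\cite[Corollary~3.6]{ST}; see also \cite{BMS}. A vertex set is \emph{independent} if it contains no edge.

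\begin{quote}
Fix $r$. Let $\mathcal A_n$ be $r$-graphs with $v_n$ vertices and average degree $d_n\to\infty$, in which every pair of vertices lies in $O(1)$ edges. Then there is a family of $\exp(o(v_n))$ vertex sets, called containers, each spanning $o(|\mathcal A_n|)$ edges, such that every independent set of $\mathcal A_n$ lies in a container.
\end{quote}

The weights below are modeled on the examples of Aharoni, Holzman and Krivelevich~\cite{AHK} for ordinary vertex covers. Fix $r\ge3$ and an integer $m\ge1$, put $\beta=1/((r+2)m)$, and let $n\to\infty$. Let $F$ be the complete $r$-partite $r$-graph with parts of size $n$. It has $N=rn^{r-1}$ facets, each lying in $n$ edges. Give each facet $s$ an independent \emph{type} $i(s)$, equal to each of $1,\dots,m$ with probability $\beta$, and to $0$ with the remaining probability $(r+1)m\beta$. Let
\[
H=\Big\{e\in F:\sum_{s\in\partial e}i(s)\ge\frac{rm}2\Big\}.
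\]
The weights $2i(s)/(rm)$ form a fractional cover. So with probability tending to $1$,
\begin{equation}\label{eq:gapfrac}
\tau^*(H)\le(1+o(1))\,\beta N\,\frac{m+1}r.
\end{equation}

Define a deterministic $r$-graph $\mathcal A_n$ on $\partial F\times\{0,\dots,m\}$. Its edges are the sets $\{(s,j_s):s\in\partial e\}$ with $e\in F$ and $\sum_sj_s\ge rm/2$. It has $\Theta(n^r)$ edges and average degree $\Theta(n)$. Two distinct facets lie in at most one edge of $F$, so every pair of vertices of $\mathcal A_n$ lies in $O(1)$ edges. Thus there are $\exp(o(N))$ containers, each spanning $o(n^r)$ edges. If $\cC$ is a cover of $H$, then $\{(s,i(s)):s\in\partial F\setminus\cC\}$ is independent in $\mathcal A_n$. Consequently
\[
\tau(H)\ge\min_W Y_W,\qquad Y_W=|\{s\in\partial F:(s,i(s))\notin W\}|,
\]
where $W$ ranges over the containers.

Fix $W$. Put $b(s)=\max\{j:(s,j)\in W\}$ if $(s,0)\in W$, and $b(s)=-rm$ otherwise. In both cases
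\[
\Pr\big((s,i(s))\notin W\big)\ge\beta\,(m-b(s)).
\]
If $e\in F$ satisfies $\sum_{s\in\partial e}b(s)\ge rm/2$, then no term of this sum is $-rm$, so $\{(s,b(s)):s\in\partial e\}$ is an edge of $\mathcal A_n$ inside $W$. This happens for only $o(n^r)$ edges $e$. Summing over $e\in F$ gives $n\sum_sb(s)\le(rm/2+o(1))n^r$, that is, $\sum_sb(s)\le(m/2+o(1))N$. Hence $\E Y_W\ge(1-o(1))\beta Nm/2$, uniformly in $W$.

For each fixed $\gamma>0$, Hoeffding's inequality gives $\Pr(Y_W\le\E Y_W-\gamma N)\le\exp(-2\gamma^2N)$. By a union bound over the containers, $\tau(H)\ge(1-o(1))\beta Nm/2$ with probability tending to $1$. Together with \eqref{eq:gapfrac}, this gives
\[
\frac{\tau(H)}{\tau^*(H)}\ge(1-o(1))\,\frac r2\cdot\frac m{m+1}.
\]
Taking first $m$ and then $n$ large proves the theorem. \qed

\end{document}
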